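\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ww}{\mathbf{w}}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\meas}{meas}

\subjclass[2020]{11J13, 11J83, 37A17, 42A38}
\keywords{Fourier dimension, badly approximable matrices, Schmidt's conjecture}

\title[Kaufman measures for Schmidt's conjecture]{Kaufman measures for Schmidt's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite intersection of sets of weighted badly approximable $m\times n$ matrices carries a probability measure whose Fourier transform decays polynomially. In particular, the set $\Bad(\frac13,\frac23)\cap\Bad(\frac23,\frac13)$ of Schmidt's conjecture has positive Fourier dimension. The main ingredient is a height function on the space of lattices which is contracted by averaging along a single unipotent direction.
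\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Measures with decaying Fourier transform make it possible to do metric number theory on sets of Lebesgue measure zero. If $\widehat\mu$ decays polynomially, then $\mu$-almost every point is normal to every base \cite{DEL} and obeys a Khintchine-type law along any given lacunary sequence \cite{PVZZ}. A set containing the support of such a probability measure is said to have positive Fourier dimension.

Let $M$ be the space of real $m\times n$ matrices. A \emph{weight} is a vector $\ww=(r_1,\dots,r_m;s_1,\dots,s_n)$ of positive numbers with $\sum r_i=\sum s_j=1$, and $\Bad(\ww)$ is the set of $A\in M$ for which
\begin{equation}\label{baddef}
\inf_{p\in\ZZ^m,\ q\in\ZZ^n\setminus\{0\}}\ \max_i|(Aq+p)_i|^{1/r_i}\cdot\max_j|q_j|^{1/s_j}>0.
\end{equation}
When $n=1$ we omit $s_1$ from the notation. Each of these sets is Lebesgue null and has full Hausdorff dimension \cite{KW}.

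For $m=n=1$ we obtain the numbers with bounded partial quotients, and Kaufman \cite{Kaufman} proved that they have positive Fourier dimension. His measures were used by Pollington and Velani \cite{PV} in their work on Littlewood's conjecture, and his theorem was extended in \cite{QR,JS,BD}. These arguments rely on continued fractions or on a similar conformal coding, and no such coding is known for a general weight. In higher dimensions, Fourier decay is available for well approximable and exactly approximable matrices; see \cite{HLW} and its references. There one can work at a very sparse sequence of scales, whereas \eqref{baddef} removes a fixed proportion of the mass at every scale.

Imposing two weights at once is harder still. Schmidt \cite{Schmidt83} conjectured that
\[ \Bad(\tfrac13,\tfrac23)\cap\Bad(\tfrac23,\tfrac13)\neq\varnothing, \]
and observed that Littlewood's conjecture would follow if this were false. The conjecture was proved by Badziahin, Pollington and Velani \cite{BPV}, and Beresnevich \cite{Ber} extended their result to vectors of any dimension. An \cite{An} in the plane, and Beresnevich, Nesharim and Yang \cite{BNY} in general, showed that weighted badly approximable vectors form winning sets. It is natural to ask whether Kaufman's theorem holds for these intersections. We show that it does.

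\begin{thm}\label{main}
Let $\ww^{(1)},\dots,\ww^{(J)}$ be weights, and put $\mathcal B=\Bad(\ww^{(1)})\cap\dots\cap\Bad(\ww^{(J)})$. There is a $\delta>0$, depending only on the weights, with the following property. For every $\varepsilon>0$ and every nonempty open set $U\subset M$, there is a probability measure $\mu$ with compact support in $U\cap\mathcal B$ such that
\[ |\widehat\mu(\xi)|\ll(1+|\xi|)^{-\delta}\qquad\text{and}\qquad \mu(B(A,r))\ll r^{mn-\varepsilon} \]
for all $\xi,A\in M$ and $r>0$.
\end{thm}

We know of no earlier construction of such a measure for unequal weights, even when $J=1$. Neither full dimension nor the winning property implies Theorem~\ref{main}. For example, the numbers which are not normal to base $2$ form a winning set \cite{Schmidt66}, and this set is null for every measure with polynomial decay.

To treat several weights together, we move the matrix $A$ along a line. On the space of lattices, this leaves only one unipotent direction with which to steer the orbit away from the cusp. The usual height functions \cite{EMM,EM} are not contracted by an average over one direction, because that direction fixes many subspaces. We show that the contraction is restored if the height is evaluated at two translates of the lattice by the centralizer.

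To state this, let $\ee_+,\ee_-$ be orthonormal vectors in $\RR^d$, let $W$ be their orthogonal complement, and let $\beta\geq1$. Put $u(\sigma)x=x+\beta\sigma\langle x,\ee_-\rangle\ee_+$ and, with respect to $\RR\ee_+\oplus\RR\ee_-\oplus W$, put
\begin{equation}\label{hz}
h(t)=\diag(e^{t/2},\,e^{-t/2},\,1),\qquad z(t)=\diag(e^{-(d-2)t/2},\,e^{-(d-2)t/2},\,e^{t}).
\end{equation}
For a lattice $\Lambda$, let $\lambda_1(\Lambda)$ be the length of a shortest nonzero vector, and let $\alpha(\Lambda)=\lambda_1(\Lambda)^{-1/2}$.

\begin{thm}\label{height}
Let $d\geq2$ and $\kappa=1/(2d+2)$. For every $T\geq0$ and every unimodular lattice $\Lambda\subset\RR^d$,
\[ \int_{-1}^1\alpha\bigl(h(T)u(\sigma)\Lambda\bigr)\,d\sigma\ll_d 1+e^{-\kappa T/(2d)}\Bigl(\alpha\bigl(z(\kappa T)\Lambda\bigr)+\alpha\bigl(z(-\kappa T)\Lambda\bigr)\Bigr). \]
\end{thm}

The idea of combining quantitative nondivergence with an auxiliary diagonal flow is due to Beresnevich \cite{Ber} and was developed in \cite{BNY}. Theorem~\ref{height} puts it in a form that can drive a Markov chain. We deduce Theorem~\ref{main} from it and from the multiple equidistribution theorem of Bj\"orklund and Gorodnik \cite{BG}. As in \cite{Kaufman}, the measure is split into an early and a late part, and the Fourier transform of the late part is averaged over the frequency. The use of equidistribution to bound a twisted average along a unipotent orbit follows Venkatesh \cite{Ven}.

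Theorem~\ref{main} shows that a point can be badly approximable for several weights and still be typical in other respects.

\begin{cor}\label{normal}
Let $\mathcal B$ be as in Theorem~\ref{main}, and fix countably many increasing sequences $(a_l)$ of positive integers. The set of $A\in\mathcal B$ for which all the sequences $(a_lA)$ are uniformly distributed modulo $\ZZ^{m\times n}$ has Hausdorff dimension $mn$. In particular, the points of $\Bad(\frac13,\frac23)\cap\Bad(\frac23,\frac13)$ which are normal to every base form a set of dimension $2$.
\end{cor}

We also obtain a version of the Pollington--Velani theorem inside $\mathcal B$.

\begin{cor}\label{littlewood}
Let $x_0$ be a badly approximable real number. The set of $A\in\mathcal B$ such that
\[ \liminf_{q\to\infty}\ q\log q\,\|qx_0\|_{\ZZ}\,\|qA_{ij}\|_{\ZZ}=0 \]
for every entry $A_{ij}$ has Hausdorff dimension $mn$.
\end{cor}

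Section~\ref{overview} sketches the proof, and Section~\ref{lattices} contains the facts about lattices that we need. In Section~\ref{framework} we define a random walk and state its properties. Theorem~\ref{height} is proved in Section~\ref{heightproof}, the properties of the walk in Section~\ref{estimates}, and Theorem~\ref{main} in Section~\ref{mainproof}. The corollaries are derived in Section~\ref{consequences}, and Section~\ref{remarks} discusses the limits of the result.

\subsubsection*{Notation}
We write $F\ll G$ or $F=O(G)$ if $|F|\leq CG$ for a constant $C$, and $F\asymp G$ if $F\ll G\ll F$. Throughout, $d=m+n$ and $e(x)=e^{2\pi ix}$. On $M$ we use the inner product $\langle\xi,A\rangle=\sum\xi_{ij}A_{ij}$ and its norm $|\cdot|$, and $\widehat\mu(\xi)=\int e(-\langle\xi,A\rangle)\,d\mu(A)$. The symbol $\|\cdot\|$ denotes the Euclidean norm on $\RR^d$ and its exterior powers, or the operator norm of a matrix. The distance from $x$ to the nearest integer is $\|x\|_{\ZZ}$.

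\section{Overview of the Proof}\label{overview}

A matrix $A$ lies in $\Bad(\ww)$ when a lattice attached to $A$ has a bounded orbit under a diagonal flow attached to $\ww$. Fix a large number $R$, and let $E$ be the matrix all of whose entries are $1$. Our measure is the law of a random matrix
\[ A_{k_0}+\sum_{k\geq k_0}R^{-k}\sigma_kE,\qquad \sigma_k\in[-1,1], \]
where $A_{k_0}$ has a bounded density. The state of the walk at time $k$ is a $J$-tuple $\Lambda$ of lattices, one for each weight. Up to a very small error, a step $\sigma$ replaces $\Lambda$ by $gu(\sigma)\Lambda$, where $g$ is diagonal and $u(\sigma)$ is unipotent. We choose $\sigma_k$ at random among the steps after which the state is still low in the cusp.

The first task is to show that there are enough such steps. In Schmidt's case, $u(\sigma)$ fixes $\ee_+\wedge\ee_-$ while $g$ contracts it, so some lattices are sent into the cusp whichever steps are taken. A useful height function must therefore detect this danger in advance. Theorem~\ref{height} gives an inequality
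\[ P\alpha\leq C+\theta^2S\alpha, \]
where $P$ averages over one step, $\theta$ is small, and $S$ is a sum of two translations commuting with $P$. The series $V=\sum_j\theta^jS^j\alpha$ then satisfies $PV\leq2C+\theta V$. There is no useful pointwise bound for $V$, but the mean of its $j$th term is $O((2\theta)^j)$. We truncate the series at $j\approx\eta k$ for a small $\eta$, and discard the few matrices at which the next terms are large. At every other matrix at least half of the steps are allowed, so the law at time $k$ has density $O(2^k)$.

The second task is to find cancellation. Suppose that $|\langle\xi,E\rangle|$ is about $R^{(1+\eta/2)k}$. Given the state $\Lambda$ at time $k$, the next $\eta k$ steps contribute to $\widehat\mu(\xi)$ a one-dimensional Fourier transform $F(\Lambda,\zeta)$ at a frequency $|\zeta|\approx R^{\eta k/2}$. By Plancherel's theorem this is small for most $\zeta$. Moving $\Lambda$ a short way along the flow has almost the same effect as dilating $\zeta$. Hence, for each $\zeta$, it is small for most $\Lambda$ with respect to Haar measure. Equidistribution transfers this to most $A$ with respect to Lebesgue measure. The saving is $R^{-ck}$ with $c$ independent of $R$, which beats the density $2^k$ once $R$ is large. Frequencies nearly orthogonal to $E$ are handled by the smoothness of the law at an early time.

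\section{The Space of Lattices}\label{lattices}

Let $G=\SL_d(\RR)$, and let $X=G/\SL_d(\ZZ)$ be the space of unimodular lattices in $\RR^d$. Integrals over $X$ and its powers are taken with respect to the invariant probability measure. The sets $\{\alpha\leq K\}$ are compact by Mahler's criterion. Since $\|y^{-1}\|^{-1}\leq\lambda_1(y\Lambda)/\lambda_1(\Lambda)\leq\|y\|$, we have
\begin{equation}\label{alphalip}
|\alpha(y\Lambda)-\alpha(\Lambda)|\leq\|y-1\|\,\alpha(\Lambda)\qquad\text{if }\|y-1\|\leq\tfrac12.
\end{equation}
For $A\in M$, put $u_A=\left(\begin{smallmatrix}I_m&A\\0&I_n\end{smallmatrix}\right)$. By the weighted form of Dani's correspondence \cite[Theorem~2.5]{K98}, we have $A\in\Bad(\ww)$ if and only if the lattices
\[ \diag(e^{r_1t},\dots,e^{r_mt},e^{-s_1t},\dots,e^{-s_nt})\,u_A\ZZ^d,\qquad t\geq0, \]
remain in a compact subset of $X$.

\subsection{Nondivergence}

A subgroup of $\Lambda$ of rank $\nu$ is \emph{represented} by the exterior product $v\in\bigwedge^\nu\RR^d$ of a basis. Minkowski's theorem gives
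\begin{equation}\label{minkowski}
\|v\|\gg_d\lambda_1(\Lambda)^\nu.
\end{equation}
We use Kleinbock's refinement \cite[Theorem~2.2]{K08} of the Kleinbock--Margulis estimate \cite{KM98}. The norm of an affine vector-valued function on $\RR$ is $(C,1)$-good in the sense of those papers, for an absolute constant $C$, so the following is a special case.

\begin{prop}\label{qnd}
Let $\Lambda\in X$ and $0<\varrho\leq1$. Let $y:\RR\to G$ be such that $\sigma\mapsto y(\sigma)v$ is affine for every $v$ in every exterior power of $\RR^d$. Suppose that $\sup_{|\sigma|\leq1}\|y(\sigma)v\|\geq\varrho^\nu$ whenever $v$ represents a subgroup of $\Lambda$ of rank $\nu\geq1$. Then, for every $x>0$,
\[ \meas\{\sigma\in[-1,1]:\lambda_1(y(\sigma)\Lambda)<x\}\ll_d x/\varrho. \]
\end{prop}

For averages over all the entries of $A$, a direct count is enough.

\begin{lem}\label{moment}
Let $a=\diag(a_1,a_2)\in G$ have blocks of sizes $m$ and $n$, with $\|a_1^{-1}\|\leq1$ and $\|a_2\|\leq1$. Then
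\[ \int_{[0,1]^{mn}}\alpha(au_A\ZZ^d)\,dA\ll_d1. \]
\end{lem}

\begin{proof}
Let $0<x<1$. If the nonzero vector $(a_1(Aq+p),a_2q)$ has length less than $x$, then $q\neq0$ and $\|a_2q\|\leq1$. The unit cubes centered at these $q$ lie in $\{y:\|a_2y\|\leq1+\sqrt n\}$, so there are $O(|\det a_2|^{-1})$ of them. For each one, $Aq$ is uniformly distributed on $\RR^m/\ZZ^m$. Hence a suitable $p$ exists for a set of $A$ of measure $O(x^m|\det a_1|^{-1})$. As $\det a=1$, we have $\lambda_1(au_A\ZZ^d)<x$ on a set of measure $O(x)$, and the lemma follows.
\end{proof}

\subsection{Multiple equidistribution}

For a vector $\mathbf t\in\RR_{>0}^d$ with $t_1+\dots+t_m=t_{m+1}+\dots+t_d$, let $a(\mathbf t)=\diag(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_d})$. The next result is due to Kleinbock and Margulis \cite{KM12} for $J=1$, and to Bj\"orklund and Gorodnik in general.

\begin{prop}[{\cite{BG}}]\label{multiple}
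For each $J\geq1$ there are $c>0$ and an integer $N$, depending only on $J,m,n$, such that the following holds. Let $\varphi_1,\dots,\varphi_J$ be smooth functions supported in a compact set $\Omega_0\subset X$, and let $\mathbf t^{(1)},\dots,\mathbf t^{(J)}$ be as above. Then
\[ \int_{[0,1]^{mn}}\prod_{i=1}^J\varphi_i\bigl(a(\mathbf t^{(i)})u_A\ZZ^d\bigr)\,dA=\prod_{i=1}^J\int_X\varphi_i+O_{\Omega_0,J}\Bigl(e^{-cD}\prod_{i=1}^J\|\varphi_i\|_{C^N}\Bigr), \]
where $D$ is the least of all the coordinates of the $\mathbf t^{(i)}$ and all the distances $\|\mathbf t^{(i)}-\mathbf t^{(i')}\|$ with $i\neq i'$.
\end{prop}

\section{The random walk framework}\label{framework}

We may assume that the weights in Theorem~\ref{main} are distinct and that $U$ lies in a unit cube.

\subsection{The flows}\label{flows}

Consider first a single weight. Put $\omega=\max r_i+\max s_j$ and
\[ g(t)=\diag(e^{r_1t/\omega},\dots,e^{r_mt/\omega},e^{-s_1t/\omega},\dots,e^{-s_nt/\omega}). \]
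Conjugating $u_A$ by $g(t)$ multiplies $A_{ij}$ by $e^{(r_i+s_j)t/\omega}$. Call the position $(i,j)$ \emph{fast} if $r_i+s_j=\omega$, and let $E'$ be the matrix with ones in the fast positions and zeros elsewhere.

Write $\RR^d=\RR^m\oplus\RR^n$. Let $\ee_+\in\RR^m$ be the normalized sum of the coordinate vectors for which $r_i$ is maximal, and define $\ee_-\in\RR^n$ in the same way from the $s_j$. Then $u(\sigma):=u_{\sigma E'}$ has the form required in Theorem~\ref{height}, with $1\leq\beta\leq d$, and
\begin{equation}\label{commute}
g(t)u(\sigma)=u(e^t\sigma)g(t).
\end{equation}
Define $h(t)$ and $z(t)$ by \eqref{hz}, and put $b(t)=g(t)h(-t)$. Since $\ee_\pm$ are eigenvectors of $g(t)$, the matrices $g(t),h(t),b(t),z(t)$ commute with one another. They are positive definite and preserve $\RR^m$ and $\RR^n$. By the choice of $\omega$, the matrix $b(t)$ is scalar on $\RR\ee_+\oplus\RR\ee_-$. Thus $b(t)$ and $z(t)$ both commute with $u(\sigma)$.

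We now make this construction for each of the $J$ weights. From here on, except in Section~\ref{heightproof}, the symbols $g(t),u(\sigma),h(t),b(t),z(t)$ denote the resulting elements of $G^J$, which act on $Y=X^J$. The norm of an element of $G^J$ is the largest norm of a component. For $\Lambda\in Y$, we let $\alpha(\Lambda)$ be the sum of $\alpha$ over the components, so that \eqref{alphalip} still holds. A function $F$ on $Y$ is \emph{$H$-Lipschitz} if $|F(y\Lambda)-F(\Lambda)|\leq H\|y-1\|$ for all $y\in G^J$ and $\Lambda\in Y$.

Let $R=e^T\geq2$, and write $g=g(T)$, $b=b(T)$ and $z=z(\kappa T)$. Define
\[ \Lambda_k(A)=g^k\,(u_A\ZZ^d,\dots,u_A\ZZ^d)\in Y. \]
This is periodic in each entry of $A$. Choose $c_0\in(0,1]$ such that, for each weight, every $r_i/\omega$ and $s_j/\omega$ is at least $c_0$, and $(r_i+s_j)/\omega\leq1-c_0$ at every position which is not fast. For $|\tau|\leq2$, each component satisfies $g^ku_{R^{-k}\tau E}\,g^{-k}=u_Bu(\tau)$ for some $B$ with $|B_{ij}|\leq2R^{-c_0k}$. Hence, for $l\geq0$,
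\begin{equation}\label{compare}
\Lambda_{k+l}(A+R^{-k}\tau E)=y\,g^lu(\tau)\Lambda_k(A)\qquad\text{with}\quad\|y^{\pm1}-1\|\ll_d R^{l-c_0k}.
\end{equation}

We use Proposition~\ref{multiple} through the following lemma.

\begin{lem}\label{equi}
There is a $c_1>0$, depending only on the weights, such that the following holds. If $\Omega\subset Y$ is compact and $F:Y\to[0,1]$ is $H$-Lipschitz with $H\geq1$, then
\[ \int_{[0,1]^{mn}}(1_\Omega F)(\Lambda_k(A))\,dA\leq\int_YF+O_\Omega(HR^{-c_1k}). \]
\end{lem}

\subsection{The height function}

Let $\psi(\sigma)=\max(1-|\sigma|,0)$, which is a probability density. For a function $F$ on $Y$, put
\[ PF(\Lambda)=\int F(gu(\sigma)\Lambda)\psi(\sigma)\,d\sigma,\qquad SF(\Lambda)=F(bz\Lambda)+F(bz^{-1}\Lambda). \]
These operators are positive and commute. Since $gu(\sigma)=h(T)u(\sigma)b$, applying Theorem~\ref{height} to each component of $b\Lambda$ gives
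\begin{equation}\label{onestep}
P\alpha\leq C_1+\theta^2S\alpha,\qquad \theta^2:=C_1R^{-\kappa/(2d)},
\end{equation}
where $C_1$ depends only on $d$ and $J$. Set
\[ \eta=\frac{\min(c_0,c_1)}{10},\qquad c_2=\frac{\eta\kappa}{8d}. \]
Neither number depends on $R$, and $c_2\leq\eta/12$. Since $\theta^\eta=C_1^{\eta/2}R^{-2c_2}$, we can fix $R$ so large that
\begin{equation}\label{Rchoice}
\theta\leq\tfrac1{16},\qquad 2(2\theta)^\eta\leq R^{-c_2},\qquad R^{\eta/12}\geq4,\qquad R^\varepsilon\geq2.
\end{equation}
Define
\[ V_L=\sum_{j=0}^L\theta^jS^j\alpha,\qquad L_k=\lfloor\eta k\rfloor. \]
Let $k_0$ be a large integer, such that $L_k\geq1$ and $\frac32(L_k+2)\leq c_0k$ for all $k\geq k_0$.

\begin{lem}\label{drift}
For every $L\geq0$ we have $PV_L\leq2C_1+\theta V_{L+1}$. Moreover, there is a $C_2$, depending only on $d$ and $J$, such that
\[ \int_{[0,1]^{mn}}S^j\alpha(\Lambda_k(A))\,dA\leq C_22^j\qquad(k\geq k_0,\ \ 0\leq j\leq L_k+2). \]
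\end{lem}

\subsection{The walk}

Fix a Lipschitz probability density $\Psi$ with compact support in $U$, and put $K=\max(8C_1,4C_2\sup\Psi)$. Let $\Theta(x)$ equal $1$ for $x\leq1$, $2-x$ for $1\leq x\leq2$, and $0$ for $x\geq2$. For $\Lambda\in Y$, define
\[ \chi_k(\Lambda)=\Theta\bigl(V_{L_k}(\Lambda)/K\bigr),\qquad p_k(\sigma,\Lambda)=\frac{\psi(\sigma)\,\chi_{k+1}(gu(\sigma)\Lambda)}{\max\bigl(P\chi_{k+1}(\Lambda),\frac12\bigr)}. \]
Then
\begin{equation}\label{pbasic}
0\leq p_k(\sigma,\Lambda)\leq2\psi(\sigma),\qquad\int p_k(\sigma,\Lambda)\,d\sigma\leq1,
\end{equation}
and the integral equals $1$ when $P\chi_{k+1}(\Lambda)\geq\frac12$.

The density $f_k$ of the walk at time $k$ is defined by $f_{k_0}(A)=\Psi(A)\chi_{k_0}(\Lambda_{k_0}(A))$ and
\[ f_{k+1}(A)=\int f_k(A-R^{-k}\sigma E)\,p_k\bigl(\sigma,\Lambda_k(A-R^{-k}\sigma E)\bigr)\,d\sigma. \]
For bounded measurable $\Phi$, this gives
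\begin{equation}\label{step}
\int\Phi f_{k+1}=\iint\Phi(A+R^{-k}\sigma E)\,p_k(\sigma,\Lambda_k(A))\,f_k(A)\,d\sigma\,dA.
\end{equation}
By \eqref{pbasic}, we have $\int f_k\leq1$ and
\begin{equation}\label{density}
0\leq f_k\leq2^k\sup\Psi.
\end{equation}
If $k_0$ is large, all the $f_k$ are supported in one compact subset of $U$.

In the following statements and their proofs, implied constants may depend on the weights, $R$ and $\Psi$, but not on $k$ or $k_0$. We first record how the law of a step depends on the state.

\begin{lem}\label{stable}
For $k\geq k_0$, $\Lambda\in Y$, $y\in G^J$ and $|t|\leq1$, we have
\begin{gather}
|\chi_k(y\Lambda)-\chi_k(\Lambda)|+\int|p_k(\sigma,y\Lambda)-p_k(\sigma,\Lambda)|\,d\sigma\ll R^{3\eta k}\|y-1\|,\label{plip}\\
\int|e^tp_k(e^t\sigma,g(t)\Lambda)-p_k(\sigma,\Lambda)|\,d\sigma\ll|t|.\label{pdilate}
\end{gather}
\end{lem}

The walk stays low in the cusp and loses very little mass.

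\begin{prop}\label{survive}
If $k_0$ is large enough, then for every $k\geq k_0$ we have $V_{L_k}(\Lambda_k(A))\leq3K$ whenever $f_k(A)>0$, and
\[ 0\leq\int f_k-\int f_{k+1}\ll R^{-c_2k},\qquad\int f_k\geq\tfrac14. \]
\end{prop}

We fix such a $k_0$. The main Fourier estimate concerns frequencies with a large component along $E$.

\begin{prop}\label{along}
If $k\geq k_0$ and $|\langle\xi,E\rangle|\geq R^{(1+\eta/2)k}$, then $\widehat f_{k+L_k}(\xi)\ll R^{-\eta k/12}$.
\end{prop}

For the other frequencies a much cruder bound will do.

\begin{prop}\label{across}
If $k\geq k_0$ and $\xi\neq0$, then $\widehat f_k(\xi)\ll R^{2k}/|\xi|$.
\end{prop}

\section{Proof of Theorem \ref{height}}\label{heightproof}

In this section we work in a single copy of $G$. The theorem rests on the following inequality. It fails for general elements of $\bigwedge^\nu\RR^d$ when $2\leq\nu\leq d-2$, so decomposability is essential.

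\begin{lem}\label{wedge}
Let $1\leq\nu\leq d-1$, let $v\in\bigwedge^\nu\RR^d$ be decomposable, and let $T\geq0$. Then
\[ \sup_{|\sigma|\leq1}\|h(T)u(\sigma)v\|\geq\tfrac14e^{\kappa T}\min_\pm\|z(\pm\kappa T)v\|. \]
\end{lem}

\begin{proof}
We may scale $v$ so that the supremum is $1$. Write
\[ v=v_0+\ee_+\wedge v_++\ee_-\wedge v_-+\ee_+\wedge\ee_-\wedge v_2, \]
where $v_0,v_\pm,v_2$ lie in the exterior algebra of $W$. The four terms are orthogonal, and
\[ h(T)u(\sigma)v=v_0+e^{T/2}\ee_+\wedge(v_++\beta\sigma v_-)+e^{-T/2}\ee_-\wedge v_-+\ee_+\wedge\ee_-\wedge v_2. \]
Taking $\sigma=0$ and $\sigma=\pm1$, we find that
\begin{equation}\label{components}
\|v_0\|,\|v_2\|\leq1,\qquad\|v_+\|,\|v_-\|\leq e^{-T/2}.
\end{equation}

Let $\pi$ be the orthogonal projection onto the complement of the subspace determined by $v$. Then $\|v\wedge x\|=\|v\|\|\pi x\|$ and $\|v\wedge x\wedge x'\|=\|v\|\|\pi x\wedge\pi x'\|$ for $x,x'\in\RR^d$, so
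\[ \|v\|^2\,\|v\wedge\ee_+\wedge\ee_-\|^2\leq\|v\wedge\ee_+\|^2\,\|v\wedge\ee_-\|^2. \]
In terms of the components, this reads
\[ \bigl(\|v_0\|^2+\|v_+\|^2+\|v_-\|^2+\|v_2\|^2\bigr)\|v_0\|^2\leq\bigl(\|v_0\|^2+\|v_-\|^2\bigr)\bigl(\|v_0\|^2+\|v_+\|^2\bigr), \]
which simplifies to $\|v_0\|\|v_2\|\leq\|v_+\|\|v_-\|$. By \eqref{components}, one of $\|v_0\|$ and $\|v_2\|$ is therefore at most $e^{-T/2}$.

The matrix $z(t)$ multiplies the four terms of $v$ by $e^{\nu t}$, $e^{(\nu-d/2)t}$, $e^{(\nu-d/2)t}$ and $e^{-(d-\nu)t}$ respectively. Take $t=-\kappa T$ if $\|v_2\|\leq e^{-T/2}$, and $t=\kappa T$ otherwise. In either case three of the terms have norm at most $e^{-T/2}$, and the remaining term is multiplied by at most $e^{-\kappa T}$. Hence
\[ \|z(t)v\|\leq e^{-\kappa T}+3e^{d\kappa T-T/2}=4e^{-\kappa T}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Put $\lambda=\min_\pm\lambda_1(z(\pm\kappa T)\Lambda)$, and let $v$ represent a subgroup of $\Lambda$ of rank $\nu$. If $\nu\leq d-1$, then Lemma~\ref{wedge} and \eqref{minkowski} give
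\[ \sup_{|\sigma|\leq1}\|h(T)u(\sigma)v\|\geq ce^{\kappa T}\lambda^\nu\geq(ce^{\kappa T/d}\lambda)^\nu \]
for some $c=c(d)\in(0,1]$. If $\nu=d$, the supremum is $1$. We have seen that $h(T)u(\sigma)v$ is affine in $\sigma$. Thus Proposition~\ref{qnd} applies with $\varrho=\min(1,ce^{\kappa T/d}\lambda)$, and
\[ \int_{-1}^1\alpha(h(T)u(\sigma)\Lambda)\,d\sigma\ll_d\int_0^\infty\min\Bigl(1,\frac1{\varrho x^2}\Bigr)dx\ll\varrho^{-1/2}\ll_d1+e^{-\kappa T/(2d)}\lambda^{-1/2}.\qedhere \]
\end{proof}

\section{The random walk estimates}\label{estimates}

We return to the notation of Section~\ref{framework}. The function $S^j\alpha(\Lambda)$ is a sum of $2^j$ terms $\alpha(a\Lambda)$, where $a=b^jz^l$ with $|l|\leq j$. The eigenvalues of $b$ lie in $[R^{-1},R]$ and those of $z$ lie in $[R^{-1/2},R^{1/2}]$. Every such $a$ therefore satisfies
\begin{equation}\label{anorm}
\|a^{\pm1}\|\leq R^{3j/2}.
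\end{equation}

\subsection{Proof of Lemma \ref{equi}}

Choose a compact set $\Omega_0\subset X$ with $\Omega\subset\Omega_0^J$, and let $0<\varrho\leq1$. There are $O_\Omega(\varrho^{-d^2})$ smooth functions $\varphi_i\geq0$ on $X$ with the following properties. Their sum is at most $1$, and equals $1$ on $\Omega_0$. They are supported in a compact set depending only on $\Omega_0$, and $\|\varphi_i\|_{C^N}\ll_\Omega\varrho^{-N}$. Finally, each $\varphi_i$ is supported in $\{yx_i:\|y-1\|\leq\varrho\}$ for some $x_i\in X$. Put
\[ F^\sharp=\sum_{i_1,\dots,i_J}F(x_{i_1},\dots,x_{i_J})\,\varphi_{i_1}\otimes\dots\otimes\varphi_{i_J}. \]
Then $1_\Omega F\leq F^\sharp+H\varrho$ and $F^\sharp\leq F+H\varrho$.

The components of $g^k$ are the matrices $a(kT\ww/\omega)$, as $\ww$ runs over the weights. The vectors $\ww/\omega$ have positive coordinates, and they are distinct because distinct weights are not proportional. Hence $D\gg kT$ in Proposition~\ref{multiple}, with a constant depending only on the weights. Applying that proposition to each term of $F^\sharp$, we obtain
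\[ \int_{[0,1]^{mn}}(1_\Omega F)(\Lambda_k(A))\,dA\leq\int_YF+2H\varrho+O_\Omega\bigl(\varrho^{-J(d^2+N)}R^{-c'k}\bigr), \]
where $c'>0$ depends only on the weights. Now take $\varrho=R^{-c_1k}$ with $c_1=c'/(J(d^2+N)+1)$. \qed

\subsection{Proof of Lemma \ref{drift}}

Since $P$ commutes with $S$ and $S1=2$, the inequality \eqref{onestep} gives
\[ PV_L=\sum_{j=0}^L\theta^jS^jP\alpha\leq C_1\sum_{j=0}^L(2\theta)^j+\theta\sum_{j=0}^L\theta^{j+1}S^{j+1}\alpha\leq2C_1+\theta V_{L+1}. \]
Now let $j\leq L_k+2$, and let $a$ be as in \eqref{anorm}. Each component of $ag^k$ is a block matrix $\diag(a_1,a_2)$ with
\[ \|a_1^{-1}\|,\ \|a_2\|\leq R^{3j/2-c_0k}\leq1. \]
The second assertion follows by applying Lemma~\ref{moment} to each component of each of the $2^j$ terms. \qed

\subsection{Proof of Lemma \ref{stable}}

For $a$ as in \eqref{anorm} with $j\leq L$, we have $ay\Lambda=(aya^{-1})a\Lambda$ and $\|aya^{-1}-1\|\leq R^{3L}\|y-1\|$. Thus \eqref{alphalip} gives
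\begin{equation}\label{Vlip}
|V_L(y\Lambda)-V_L(\Lambda)|\leq R^{3L}\|y-1\|\,V_L(\Lambda)\qquad\text{if }R^{3L}\|y-1\|\leq\tfrac12.
\end{equation}
The function $x\mapsto\Theta(e^x)$ is bounded and Lipschitz, so $\chi_k$ is $O(R^{3\eta k})$-Lipschitz. For $|\sigma|\leq1$, conjugation by $gu(\sigma)$ increases $\|y-1\|$ by a bounded factor. Hence $\chi_{k+1}(gu(\sigma)\Lambda)$ and $P\chi_{k+1}(\Lambda)$ are also $O(R^{3\eta k})$-Lipschitz in $\Lambda$. The denominator of $p_k$ is at least $\frac12$, and \eqref{plip} follows.

The element $g(t)$ commutes with every $a$, and $\|g(t)^{\pm1}\|\leq e^{|t|}$. It therefore changes $V_L$ by a factor between $e^{-|t|/2}$ and $e^{|t|/2}$, whatever the value of $L$. So it changes $\chi_{k+1}$ by $O(|t|)$. By \eqref{commute}, the numerator of $e^tp_k(e^t\sigma,g(t)\Lambda)$ is
\[ e^t\psi(e^t\sigma)\,\chi_{k+1}\bigl(g(t)\,gu(\sigma)\Lambda\bigr). \]
This differs from the numerator of $p_k(\sigma,\Lambda)$ by $O(|t|)$ in $L^1(d\sigma)$. The integrals of the two numerators are $P\chi_{k+1}(g(t)\Lambda)$ and $P\chi_{k+1}(\Lambda)$, so the denominators also differ by $O(|t|)$. This proves \eqref{pdilate}. \qed

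\subsection{Proof of Proposition \ref{survive}}

The bound on the height holds at time $k_0$ by the definition of $\chi_{k_0}$. Suppose that $f_{k+1}(A)>0$. Then $A=A'+R^{-k}\sigma E$ for some $|\sigma|\leq1$ and some $A'$ with
\[ V_{L_{k+1}}\bigl(gu(\sigma)\Lambda_k(A')\bigr)\leq2K. \]
By \eqref{compare}, we have $\Lambda_{k+1}(A)=y\,gu(\sigma)\Lambda_k(A')$ with $R^{3L_{k+1}}\|y-1\|\ll R^{(3\eta-c_0)k}$. This is at most $\frac12$ if $k_0$ is large, and then \eqref{Vlip} gives $V_{L_{k+1}}(\Lambda_{k+1}(A))\leq3K$.

Next, let $\mathcal E_k$ be the set of $A\in U$ with $(V_{L_k+2}-V_{L_k})(\Lambda_k(A))>K$. By Lemma~\ref{drift} and Markov's inequality,
\[ \meas(\mathcal E_k)\ll(2\theta)^{L_k+1}\leq(2\theta)^{\eta k}. \]
Suppose that $f_k(A)>0$ and $A\notin\mathcal E_k$, and write $\Lambda=\Lambda_k(A)$. Then $V_{L_k+2}(\Lambda)\leq4K$. Since $1-\Theta(x)\leq x$ for $x\geq0$ and $L_{k+1}\leq L_k+1$, Lemma~\ref{drift} gives
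\[ 1-P\chi_{k+1}(\Lambda)\leq\frac{PV_{L_{k+1}}(\Lambda)}K\leq\frac{2C_1+\theta V_{L_k+2}(\Lambda)}K\leq\frac14+4\theta\leq\frac12. \]
Hence $\int p_k(\sigma,\Lambda)\,d\sigma=1$, and mass is lost only on $\mathcal E_k$. By \eqref{density} and \eqref{Rchoice},
\[ 0\leq\int f_k-\int f_{k+1}\leq\int_{\mathcal E_k}f_k\ll2^k(2\theta)^{\eta k}\leq R^{-c_2k}. \]
These losses sum to at most $\frac14$ if $k_0$ is large. Finally,
\[ 1-\int f_{k_0}\leq\frac{\sup\Psi}K\int_{[0,1]^{mn}}V_{L_{k_0}}(\Lambda_{k_0}(A))\,dA\leq\frac{2C_2\sup\Psi}K\leq\frac12, \]
so $\int f_k\geq\frac14$ for all $k\geq k_0$. \qed

\subsection{Proof of Proposition \ref{along}}

Fix $k\geq k_0$ and write $L=L_k$. We first replace the next $L$ steps of the walk by a model which depends only on the state at time $k$. For $\boldsymbol\sigma=(\sigma_0,\dots,\sigma_{L-1})\in\RR^L$, put $\tau_l=\sum_{i<l}R^{-i}\sigma_i$. For $\Lambda\in Y$ and $\zeta\in\RR$, define
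\[ \Pi_\Lambda(\boldsymbol\sigma)=\prod_{l=0}^{L-1}p_{k+l}\bigl(\sigma_l,\,g^lu(\tau_l)\Lambda\bigr),\qquad F(\Lambda,\zeta)=\int e(-\zeta\tau_L)\,\Pi_\Lambda(\boldsymbol\sigma)\,d\boldsymbol\sigma. \]
By \eqref{pbasic}, we have $|F|\leq1$, and $|\tau_l|\leq2$ on the support of $\Pi_\Lambda$.

We will use the following observation three times. Consider two products of $L$ nonnegative factors, in which the $l$th factor depends only on $\sigma_0,\dots,\sigma_l$ and has integral at most $1$ in $\sigma_l$. Suppose that the $l$th factors differ by at most $\varepsilon_l$ in $L^1(d\sigma_l)$, uniformly in the earlier variables. Then the products differ by at most $\sum\varepsilon_l$ in $L^1(d\boldsymbol\sigma)$. Indeed, one may exchange the factors one at a time and integrate the variables in decreasing order.

\begin{lem}\label{model}
For $|\zeta|\geq1$, the function $F(\cdot,\zeta)$ is $O(R^{7\eta k})$-Lipschitz, and
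\[ \int_Y|F(\Lambda,\zeta)|\,d\Lambda\ll2^L|\zeta|^{-1/3}. \]
\end{lem}

\begin{proof}
For $|\tau|\leq2$, conjugation by $g^lu(\tau)$ multiplies $\|y-1\|$ by $O(R^l)$. By \eqref{plip} and the observation above,
\[ |F(y\Lambda,\zeta)-F(\Lambda,\zeta)|\ll\sum_{l<L}R^{3\eta(k+l)+l}\,\|y-1\|\ll R^{7\eta k}\|y-1\|. \]

Now let $|t|\leq1$, and substitute $e^t\boldsymbol\sigma$ for $\boldsymbol\sigma$ in the integral defining $F(g(t)\Lambda,\zeta)$. This multiplies each $\tau_l$ by $e^t$. By \eqref{commute}, the $l$th factor together with its Jacobian becomes
\[ e^tp_{k+l}\bigl(e^t\sigma_l,\,g(t)\,g^lu(\tau_l)\Lambda\bigr). \]
Thus \eqref{pdilate} and the observation give
\begin{equation}\label{dilation}
F(g(t)\Lambda,\zeta)=F(\Lambda,e^t\zeta)+O(L|t|).
\end{equation}

The function $F(\Lambda,\cdot)$ is the Fourier transform of the image of $\Pi_\Lambda\,d\boldsymbol\sigma$ under $\tau_L$. This image has mass at most $1$. Its density is at most $2^L$, since $\Pi_\Lambda\leq2^L\prod\psi(\sigma_l)$, $\psi\leq1$, and $\tau_L-\sigma_0$ does not depend on $\sigma_0$. By Plancherel's theorem, $\int_\RR|F(\Lambda,x)|^2dx\leq2^L$. For $0<t_0\leq1$, the Cauchy--Schwarz inequality now gives
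\[ \frac1{t_0}\int_0^{t_0}|F(\Lambda,e^t\zeta)|\,dt\leq\Bigl(\frac{2^L}{t_0|\zeta|}\Bigr)^{1/2}. \]
The measure on $Y$ is invariant under $g(t)$. Hence, by \eqref{dilation},
\[ \int_Y|F(\Lambda,\zeta)|\,d\Lambda=\int_Y\frac1{t_0}\int_0^{t_0}|F(g(t)\Lambda,\zeta)|\,dt\,d\Lambda\ll\Bigl(\frac{2^L}{t_0|\zeta|}\Bigr)^{1/2}+Lt_0. \]
The lemma follows on taking $t_0=|\zeta|^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{along}]
Put $\zeta=R^{-k}\langle\xi,E\rangle$, so that $|\zeta|\geq R^{\eta k/2}$. Applying \eqref{step} $L$ times, we obtain
\[ \widehat f_{k+L}(\xi)=\int f_k(A)\,e(-\langle\xi,A\rangle)\int e(-\zeta\tau_L)\prod_{l=0}^{L-1}p_{k+l}\bigl(\sigma_l,\Lambda_{k+l}(A+R^{-k}\tau_lE)\bigr)\,d\boldsymbol\sigma\,dA. \]
By \eqref{compare}, \eqref{plip} and the observation, the inner integral differs from $F(\Lambda_k(A),\zeta)$ by
\[ \ll\sum_{l<L}R^{3\eta(k+l)+l-c_0k}\ll R^{(7\eta-c_0)k}\leq R^{-3\eta k}. \]
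Since $\alpha\leq V_{L_k}$, Proposition~\ref{survive} shows that $\Lambda_k(A)$ lies in the compact set $\Omega=\{\alpha\leq3K\}$ whenever $f_k(A)>0$. We now use \eqref{density}, followed by Lemmas~\ref{equi} and~\ref{model}:
\begin{align*}
|\widehat f_{k+L}(\xi)|&\ll2^k\int_{[0,1]^{mn}}1_\Omega(\Lambda_k(A))\,|F(\Lambda_k(A),\zeta)|\,dA+R^{-3\eta k}\\
&\ll2^k\bigl(2^L|\zeta|^{-1/3}+R^{(7\eta-c_1)k}\bigr)+R^{-3\eta k}\ll4^kR^{-\eta k/6}.
\end{align*}
By \eqref{Rchoice}, the last expression is at most $R^{-\eta k/12}$.
\end{proof}

\subsection{Proof of Proposition \ref{across}}

Fix $B\in M$ and put $\Delta_k=\int|f_k(A+B)-f_k(A)|\,dA$. We have $\Lambda_k(A+B)=y\Lambda_k(A)$ with $\|y-1\|\ll R^k|B|$. Since $\Psi$ is Lipschitz and $3\eta\leq1$, it follows from \eqref{plip} that $\Delta_{k_0}\ll R^{2k_0}|B|$.

By \eqref{step}, $f_{k+1}$ is the image of $f_k(A)p_k(\sigma,\Lambda_k(A))\,d\sigma\,dA$ under a map which commutes with translation by $B$. Therefore
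\[ \Delta_{k+1}\leq\Delta_k+\sup_A\int\bigl|p_k(\sigma,\Lambda_k(A+B))-p_k(\sigma,\Lambda_k(A))\bigr|\,d\sigma\leq\Delta_k+O(R^{2k}|B|), \]
and so $\Delta_k\ll R^{2k}|B|$ for all $k\geq k_0$. For $B=\xi/(2|\xi|^2)$, translation by $B$ changes the sign of $\widehat f_k(\xi)$. Hence $2|\widehat f_k(\xi)|\leq\Delta_k\ll R^{2k}/|\xi|$. \qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

Let $\Phi$ be a continuous function on $M$ with $|\Phi|\leq1$. By \eqref{step} and Proposition~\ref{survive},
\[ \Bigl|\int\Phi f_{k+1}-\int\Phi f_k\Bigr|\leq\sup_{A,\ |t|\leq R^{-k}}|\Phi(A+tE)-\Phi(A)|+O(R^{-c_2k}). \]
This is summable in $k$ when $\Phi$ is Lipschitz. Hence the measures $f_k\,dA$ converge weakly to a measure $\mu_0$ with compact support in $U$ and mass at least $\frac14$. Taking $\Phi(A)=e(-\langle\xi,A\rangle)$ and summing, we obtain
\begin{equation}\label{truncate}
\widehat\mu_0(\xi)=\widehat f_k(\xi)+O\bigl(|\langle\xi,E\rangle|R^{-k}+R^{-c_2k}\bigr)\qquad(k\geq k_0).
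\end{equation}
We let $\mu$ be the normalization of $\mu_0$, and verify its three properties.

We begin with the support. Let $k'\geq k\geq k_0$, and suppose that $f_{k'}(A)>0$. Then $A=A'+R^{-k}\tau E$ with $f_k(A')>0$ and $|\tau|\leq2$. Proposition~\ref{survive} and \eqref{compare} with $l=0$ give $\alpha(\Lambda_k(A))\leq C$, where $C$ does not depend on $k$ or $k'$. This is a closed condition on $A$, so it holds on the support of $\mu$ for every $k\geq k_0$. For such $A$, each of the $J$ orbits is bounded at the times $kT$, and hence at all positive times. By Dani's correspondence, the support of $\mu$ lies in $\mathcal B$.

Next we bound the mass of a ball. After time $k$ the walk moves by at most $2|E|R^{-k}$, and it never gains mass. By \eqref{density} and \eqref{Rchoice}, every open ball of radius $R^{-k}$ therefore satisfies
\[ \mu_0\bigl(B(A,R^{-k})\bigr)\leq\int_{B(A,(1+2|E|)R^{-k})}f_k\ll2^kR^{-mnk}\leq R^{-(mn-\varepsilon)k}. \]
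It follows that $\mu(B(A,r))\ll r^{mn-\varepsilon}$ for all $r>0$.

It remains to bound $\widehat\mu_0(\xi)$ for large $|\xi|$. Suppose first that $|\langle\xi,E\rangle|\geq|\xi|^{1/6}$. Let $k$ be the largest integer with $R^{(1+\eta/2)k}\leq|\langle\xi,E\rangle|$, so that $R^k\gg|\xi|^{1/12}$. We apply \eqref{truncate} at time $k+L_k$, together with Proposition~\ref{along}, to get
\[ \widehat\mu_0(\xi)\ll R^{-\eta k/12}+R^{-\eta k/2}+R^{-c_2k}\ll|\xi|^{-c_2/12}. \]
Suppose instead that $|\langle\xi,E\rangle|<|\xi|^{1/6}$. Choose $k$ with $R^k\asymp|\xi|^{1/3}$. By \eqref{truncate} and Proposition~\ref{across},
\[ \widehat\mu_0(\xi)\ll|\xi|^{-1/3}+|\xi|^{-1/6}+|\xi|^{-c_2/3}\ll|\xi|^{-c_2/12}. \]
The theorem follows with $\delta=c_2/12$, which depends only on the weights. \qed

\section{Metric consequences}\label{consequences}

Let $\mu$ be given by Theorem~\ref{main} with $U=(0,1)^{mn}$. By the mass distribution principle, a set of full $\mu$-measure has Hausdorff dimension at least $mn-\varepsilon$. As $\varepsilon$ is arbitrary, it suffices to show that the conclusion of each corollary holds $\mu$-almost everywhere.

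\begin{proof}[Proof of Corollary \ref{normal}]
Let $(a_l)$ be one of the sequences, and let $\xi\in\ZZ^{m\times n}$ be nonzero. Since $|a_l-a_{l'}|\geq|l-l'|$ and $\delta<1$,
\[ I_N:=\int\Bigl|\frac1N\sum_{l\leq N}e(a_l\langle\xi,A\rangle)\Bigr|^2d\mu(A)\ll\frac1{N^2}\sum_{l,l'\leq N}(1+|l-l'|)^{-\delta}\ll N^{-\delta}. \]
Thus $\sum I_N/N$ converges. By the criterion of Davenport, Erd\H{o}s and LeVeque \cite{DEL}, the averages tend to $0$ for $\mu$-almost every $A$. There are countably many choices of $\xi$ and of the sequence, so Weyl's criterion gives the result. For normality, take the sequences of powers of each base.
\end{proof}

\begin{proof}[Proof of Corollary \ref{littlewood}]
We use the following consequence of \cite[Theorem~1]{PVZZ}. Let $\mu'$ be a probability measure on $[0,1]$ with polynomial Fourier decay, let $(q_l)$ be a lacunary sequence of positive integers, and let $\varepsilon_l\in(0,1]$ have divergent sum. Then, for $\mu'$-almost every $x$, we have $\|q_lx\|_{\ZZ}\leq\varepsilon_l$ for infinitely many $l$.

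Let $\mu'$ be the law of $A_{ij}$, and let $q_l$ be the denominators of the convergents of $x_0$. Since $x_0$ has bounded partial quotients, this sequence is lacunary and $\log q_l\asymp l$. Also $q_l\|q_lx_0\|_{\ZZ}\leq1$. Taking $\varepsilon_l=1/(l\log(l+2))$, we find that almost surely
\[ q_l\log q_l\,\|q_lx_0\|_{\ZZ}\,\|q_lA_{ij}\|_{\ZZ}\ll1/\log(l+2) \]
for infinitely many $l$.
\end{proof}

\section{Remarks on the Exponent}\label{remarks}

Our value of $\delta$ is small, and we have not tried to optimize it. There is, however, an obstruction to very fast decay: if a probability measure $\mu$ has compact support in $\Bad(\ww)$ and $\widehat\mu(\xi)\ll|\xi|^{-\delta}$, then
\[ \delta\leq\frac{mn}{m+n}. \]
Thus, for $m+n\geq3$, the exponent in Theorem~\ref{main} cannot approach $mn/2$.

To see this, we may suppose that $\delta<m$. By Baire's theorem, the infimum in \eqref{baddef} is at least some $c>0$ on a nonempty relatively open part of the support. Multiplying $\mu$ by a smooth cutoff preserves the decay, so we may assume that this holds on the whole support. Choose $j$ with $s_j\geq1/n$. Let $q$ be a large integer and put $Q=q^{1/s_j}\leq q^n$. Then $q$ times the $j$th column of $A$ avoids, modulo $\ZZ^m$, the box $|x_i|<(c/Q)^{r_i}$, whose volume is $\asymp Q^{-1}$. A smooth bump $\varphi$ of mean $1$ adapted to this box satisfies $\sum_{\|l\|\leq H}|\widehat\varphi(l)|\ll\min(H^m,Q)$ for $H\geq1$. Integrating its Fourier series against $\mu$ gives
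\[ 1\ll\sum_{l\in\ZZ^m\setminus\{0\}}|\widehat\varphi(l)|\,(q\|l\|)^{-\delta}\ll q^{-\delta}Q^{1-\delta/m}\leq q^{\,n-\delta(m+n)/m}, \]
and the bound follows on letting $q\to\infty$.

Finally, the winning property in \cite{An,BNY} allows countably many weights, while Theorem~\ref{main} allows only finitely many. The exponent $c_1$ in Lemma~\ref{equi} deteriorates as $J$ grows or as two weights approach each other, so our argument gives no exponent that is uniform over an infinite family. We do not know whether every countable intersection of the sets $\Bad(\ww)$ has positive Fourier dimension.

\end{document}
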